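\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{The Complexity of Numerical Polynomial Factorization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines how accurate the coefficients of a polynomial must be for its numerical factorization to be tractable. For every polynomial of degree $d$, in any number of variables and given only by a black box, a randomized polynomial-time algorithm finds a factorization with backward error $\delta$ that refines every factorization of every polynomial within $\delta^{14d^3}$ of the data. Here $\delta\le 2^{-d^C}$ for an absolute constant $C$. Nothing is assumed about multiplicities or conditioning, and the accuracy required does not depend on the number of variables. The exponent $3$ is optimal: for every $\eta>0$, it is NP-hard to distinguish bivariate polynomials within $\delta^{d^{3-\eta}}$ of a factorable polynomial from those at distance more than $\delta$. These two results locate the threshold of tractability in Kaltofen's problem on the factorization of nearby polynomials.
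\end{abstract}

\section{Introduction}

Factoring a multivariate polynomial with exact coefficients takes polynomial time, even when the polynomial is available only through a black box that evaluates it \cite{KT}. Much less is known when the coefficients are inexact. Wu and Zeng \cite{WZ} showed that the problem can be made well posed: for sufficiently accurate data, the nearest point on the most singular nearby factorization manifold recovers the underlying factorization. Their theory does not say how accurate the data must be, or whether that manifold can be found efficiently. The basic complexity question is Open Problem~1 of Kaltofen \cite{Kal00}, which asks whether one can decide in polynomial time if a bivariate rational polynomial lies within a given distance of a factorable one.

One source of difficulty is that unique factorization fails for inexact data.

\begin{example}\label{e:intro}
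Let $0<q\le 1/2$ and $f=s^kt^k-q^k$. Within the tolerance $q^k$ there are two different factorizations,
\[
\prod_{\omega^k=1}(st-\omega q)\qquad\text{and}\qquad s^k\,t^k .
\]
A list of factors from which both can be assembled must consist of linear polynomials. Each conic $st-\omega q$ has relative distance at least $q/2$ from every product of two linear polynomials, and it is within $q$ of $s\cdot t$. A common refinement therefore exists, but it has only about $1/k$ as many correct digits as the data.
\end{example}

We prove that a common refinement always exists, that it can be computed in polynomial time, and that the worst-case loss of digits is a factor of order $d^3$ in degree $d$. Write $\rad(f)$ for the relative distance from $f$ to the factorable polynomials, and let $\delta\le 2^{-d^C}$.

The Universal Factorization Theorem (Theorem~\ref{t:main}) gives one factorization, with backward error $\delta$, from which all factorizations within $\delta^{14d^3}$ of $f$ are obtained by regrouping, to accuracy $\delta$. The algorithm uses $(d+1)^2$ values of $f$, and its running time is polynomial in both the degree and the number of variables. In particular it distinguishes
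\[
\rad(f)\le\delta^{14d^3}\qquad\text{from}\qquad \rad(f)>\delta .
\]
The Factorization Hardness Theorem (Theorem~\ref{t:hard}) shows that for every $\eta>0$ it is NP-hard, already in two variables, to distinguish
\[
\rad(f)\le\delta^{d^{3-\eta}}\qquad\text{from}\qquad \rad(f)>\delta .
\]
Thus Kaltofen's problem is hard until the gap between its two cases reaches the exponent $d^{3-o(1)}$, and it is tractable from the exponent $14d^3$ on. We also obtain a numerical Bertini theorem whose constants do not depend on the number of variables, and small arithmetic circuits for the approximate factors of a polynomial that has a small circuit.

Earlier guarantees for inexact data cover special cases or one side of the problem. Sch\"onhage \cite{Sch} treated one variable. Hitz, Kaltofen and Lakshman \cite{HKL} find the nearest factorable polynomial in polynomial time when the degree of one factor is fixed. Kaltofen and May \cite{KM} derive lower bounds for $\rad(f)$ from Ruppert's criterion \cite{Rup}. The algorithms of \cite{SSKS,SVW,GH,GKMYZ,KMYZ} compute approximate factors, but to our knowledge none has a backward error bound valid for all inputs. The recent hardness theorem of \cite{CGHN} concerns exact sparse polynomials of exponential degree, whereas our hard instances are dense.

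Several ideas used here come from that literature and from exact factorization. Bajaj, Canny, Garrity and Warren \cite{BCGW} read factors from the connected components of a curve with its critical fibers removed, and monodromy grouping \cite{SVW,GH} is a numerical form of this idea. We use instead the components of a thickened curve $|F|\le\tau$, at a level $\tau$ chosen to avoid critical values. Factoring on a random plane and lifting by power series is the scheme of Kaltofen \cite{Kal89} and Kaltofen and Trager \cite{KT}; see \cite{BDS} for a survey. That scheme rests on an effective Hilbert irreducibility theorem \cite{Kal95}, which we replace by an estimate valid for approximate factors. The hardness proof uses the degeneration of a B\'ezier curve to its control polygon \cite{GSZ} and the linear trace test \cite{SSKS,SVW}.

\section{Preliminaries}

We work with complex forms of degree $d\ge2$ in $n$ variables, and $\|f\|$ is the Euclidean norm of the coefficient vector. A polynomial of total degree at most $d$ is identified with its homogenization of degree $d$, which has the same norm. Thus we use total degrees where \cite{WZ} uses tuples of partial degrees. As in \cite{WZ}, $\sin(p,p')$ is the sine of the angle between the coefficient vectors of two forms of the same degree. It is a metric on nonzero forms up to scaling, and $\sin(p,p')\le\|p-p'\|/\|p\|$.

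A {\bf factorization} is an expression $\alpha p_1^{e_1}\cdots p_k^{e_k}$, where $\alpha\ne0$, the $p_j$ are nonzero forms of positive degree, $e_j\ge1$, and $\sum e_j\deg p_j=d$. The $p_j$ need not be irreducible or coprime. For $f\neq0$ put
\[
\rad(f)=\min\bigl\{\|f-gh\|/\|f\| \;:\; g,h \text{ forms of positive degrees with sum } d\bigr\}.
\]

\begin{define}
The factorization $g_1^{m_1}\cdots g_r^{m_r}$ {\bf $\delta$-refines} $\alpha p_1^{e_1}\cdots p_k^{e_k}$ if there are integers $a_{ji}\ge0$ such that, for all $i$ and $j$,
\[
\sum_j e_ja_{ji}=m_i,\qquad \sum_i a_{ji}\deg g_i=\deg p_j,\qquad
\sin\Bigl(p_j,\prod_i g_i^{a_{ji}}\Bigr)\le\delta .
\]
\end{define}

The letter $B$ denotes a bound of the form $2^{d^{O(1)}}$ with an absolute implied constant. It may grow from one occurrence to the next, but it never depends on $n$, $f$ or $\delta$. The integer $C$ is an absolute constant, chosen last so that $2^{d^C}$ exceeds each of the finitely many bounds $B$ that we need. A tolerance $\delta$ is {\bf admissible} if it is a power of $1/2$ and $\delta\le2^{-d^C}$. A larger tolerance can always be replaced by an admissible one.

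A {\bf black box} for $f$ returns its value at any point of $\Q(i)^n$. We assume that these values lie in $\Q(i)$ and count their bit length as part of the input size. As in \cite{WZ}, it is $f$ itself that is the inexact datum.

We use two standard algorithmic facts. The roots of a univariate polynomial over $\Q(i)$ can be isolated, and approximated to any number of bits, in polynomial time \cite{Sch}. For a set defined by rational polynomial inequalities in a fixed number of real variables, the connected components, and the component containing a given algebraic point, can be computed in polynomial time \cite{SS}, \cite[Ch.~16]{BPR}.

We also use the inequality of Carbery and Wright \cite[Theorem~8]{CW}. If $\xi$ is a standard complex Gaussian vector and $p\ne0$ has degree at most $D$, then
\begin{equation}\label{cw}
\Pr\bigl[\,|p(\xi)|\le\lambda\,(\mathbb{E}|p(\xi)|^2)^{1/2}\bigr]\le C_0D\lambda^{1/D}\qquad(\lambda>0)
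\end{equation}
with an absolute constant $C_0$.

\begin{lemma}\label{l:typ}
Let $p$ be a polynomial of degree at most $d^2$ in $N$ variables, and let $\xi$ be a standard complex Gaussian vector in $\C^N$. With probability at least $1-(d+1)^{-10d}$,
\begin{equation}\label{typ}
\|p\|/B\;\le\;|p(\xi)|\;\le\;B\|p\| .
\end{equation}
This remains true when $\xi$ is rounded to $(Nd)^{O(1)}$ binary places.
\end{lemma}

\begin{proof}
Put $D=d^2$ and $\omega=(d+1)^{-10d}$. We have $\mathbb{E}|p(\xi)|^2=\sum_\alpha\alpha!\,|p_\alpha|^2$, which lies between $\|p\|^2$ and $D!\,\|p\|^2$. By (\ref{cw}) and Markov's inequality, each side of (\ref{typ}) fails with probability at most $\omega/3$. Also $\|\xi\|^2\le3N/\omega$ except with probability $\omega/3$. On that event, rounding to $M$ places changes $p(\xi)$ by at most $2^{-M}(ND/\omega)^{O(D)}\|p\|$, which is below half the lower bound for some $M=(Nd)^{O(1)}$.
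\end{proof}

We call $\xi$ {\bf typical} for $p$ when (\ref{typ}) holds.

\section{Factorization on a plane}\label{s:plane}

Let $\delta$ be admissible and put $\rho=\delta^2$. Let $F\in\C[s,t]$ have total degree $d$, with coefficient $1$ at $t^d$. The critical values of $F(s,\cdot)$ are the roots $w$ of
\[
R(s,w)=\prod_{t':\ \partial_tF(s,t')=0}\bigl(w-F(s,t')\bigr)=\sum_{j=0}^{d-1}R_j(s)\,w^j,
\]
where the $d-1$ critical points are counted with multiplicity. Up to a constant factor $R$ is a resultant. Each $R_j$ is a polynomial of degree less than $d^2$, and $R_{d-1}=1$. Throughout this section we assume
\begin{equation}\label{hyp}
\|F\|\le B,\qquad \|R_j\|\le B\,|R_j(0)|\quad\text{for all } j .
\end{equation}
The roots of $F(s,\cdot)$ then satisfy $|t|\le B(1+|s|)$.

\begin{lemma}\label{l:level}
There are a level $\tau=\rho^{6kd^2}$, with $1\le k\le d$, and an index $j$ such that
\begin{equation}\label{dom}
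|R_j(0)|\,\tau^j\;\ge\;\rho^{-3d^2}|R_i(0)|\,\tau^i\qquad\text{for all } i\ne j .
\end{equation}
For such a pair, no critical value of $F(s,\cdot)$ has modulus $\tau$ when $s$ lies in
\[
U=\bigl\{s:\ |s|<1/\rho,\ \ |R_j(s)|>\rho^{d^2}|R_j(0)|\bigr\}.
\]
\end{lemma}

\begin{proof}
The convex function $x\mapsto\max_i(\log|R_i(0)|+ix)$ has at most $d-1$ break points. The $d$ open intervals with centers $6kd^2\log\rho$ and radius $3d^2\log(1/\rho)$ are disjoint, so one of them contains no break point. A single index $j$ attains the maximum at both ends of that interval, which gives (\ref{dom}).

For $s\in U$, (\ref{hyp}) gives $|R_i(s)|\le B\rho^{-d^2}|R_i(0)|$. Hence
\[
\sum_{i\ne j}|R_i(s)|\tau^i\le B\rho^{2d^2}|R_j(0)|\tau^j<|R_j(s)|\tau^j ,
\]
and $R(s,w)\neq0$ for $|w|=\tau$.
\end{proof}

Fix such a pair and consider the thickened curve
\[
X=\{(s,t):\ s\in U,\ |F(s,t)|\le\tau\}.
\]
A {\bf block} over $s$ is a connected component of the fiber of $X$ over $s$. Every block contains a root of $F(s,\cdot)$, by the minimum modulus principle. The fiber is covered by the $d$ discs of radius $\tau^{1/d}$ about the roots, so every block has diameter at most $2d\tau^{1/d}\le\rho$.

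By Lemma~\ref{l:level}, the boundary $|F(s,\cdot)|=\tau$ of each fiber is a regular level set. Hence the proper map $X\to U$ is locally trivial, and the blocks form a finite covering space of $U$. By the argument principle, the number of roots in a block $\beta$ is locally constant, and their mean $z_\beta(s)$ is locally holomorphic in $s$. Roots are counted with multiplicity.

Let $U_0$ be the component of $U$ containing $0$. A {\bf class} is a connected component $Y$ of $X$ that meets the line $s=0$. Over every point of $U_0$, the class $Y$ has the same number $k_Y$ of blocks, and each of them contains the same number $m_Y$ of roots. The polynomial
\[
\Gamma_Y(s,t)=\prod_{\beta\subset Y\text{ over }s}\bigl(t-z_\beta(s)\bigr)=\sum_{l=0}^{k_Y}\varphi_l(s)\,t^{k_Y-l}
\]
has coefficients that are single-valued and holomorphic on $U_0$, with $|\varphi_l(s)|\le B(1+|s|)^l$. Let $G_Y$ be its Taylor polynomial of total degree $k_Y$ at $(0,0)$.

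\begin{lemma}\label{l:tail}
The set $U_0$ contains a disc $|s|\le1/B$. The Taylor coefficients $\varphi_{l,i}$ of $\varphi_l$ at $0$ satisfy $|\varphi_{l,i}|\le B$ for $i\le d$, and $|\varphi_{l,i}|\le B\rho$ for $l<i\le d$.
\end{lemma}

\begin{proof}
Let $s_1,\dots,s_e$ be the zeros of $R_j$, so that $e<d^2$. By (\ref{hyp}), $|s_h|\ge1/B$ for all $h$. Remove the closed discs $|s-s_h|\le\rho|s_h|$ from the disc $|s|<1/(2\rho)$, and let $\Omega$ be the component of what remains that contains $0$. On $\overline\Omega$ we have
\[
|R_j(s)/R_j(0)|=\prod_h|s-s_h|/|s_h|\ge\rho^e>\rho^{d^2},
\]
so $\overline\Omega\subset U_0$. Since $\Omega$ contains a disc $|s|\le1/B$, the first assertion and the first bound follow.

For $l<i\le d$ we use
\[
\varphi_{l,i}=\frac1{2\pi\sqrt{-1}}\int_{\partial\Omega}\varphi_l(s)\,s^{-i-1}\,ds .
\]
The arcs on the outer circle contribute at most $B\rho^{i-l}\le B\rho$. On the circle about $s_h$ the integrand is at most $B/|s_h|$, and that circle has length $2\pi\rho|s_h|$. Summing over $h$ gives the second bound.
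\end{proof}

\begin{lemma}\label{l:plane}
Let $F^*=\alpha P_1^{e_1}\cdots P_k^{e_k}$, where $\deg P_j\le d_j$ and $\sum e_jd_j=d$, and suppose that $\|F^*-F\|\le B\rho^{7d^3}$. Then each $P_j$ can be scaled to have coefficient $1$ at $t^{d_j}$. With this scaling there are integers $a_{jY}\ge0$ such that
\[
\sum_je_ja_{jY}=m_Y,\qquad\sum_Ya_{jY}k_Y=d_j,\qquad
\Bigl\|P_j-\prod_YG_Y^{a_{jY}}\Bigr\|\le B\rho .
\]
\end{lemma}

\begin{proof}
The coefficient of $t^d$ in $F^*$ is nonzero, which gives the scaling. On $X$ we have $|s|,|t|\le B/\rho$, and therefore
\[
|F^*-F|\le B\rho^{7d^3-d}<\rho^{6d^3}\le\tau .
\]
By Rouch\'e's theorem, every block contains as many roots of $F^*$ as of $F$, and this accounts for all $d$ roots of $F^*(s,\cdot)$. Since $F^*$ does not vanish on the boundary of any block, the number of roots of $P_j$ in a block is locally constant. It is therefore a constant $a_{jY}$ on each class $Y$. This proves the two identities.

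Every root of $P_j(s,\cdot)$ is within $\rho$ of the mean $z_\beta(s)$ of its block. On the disc $|s|\le1/B$, the coefficients in $t$ of $P_j-\prod_Y\Gamma_Y^{a_{jY}}$ are thus at most $B\rho$. By Cauchy's estimates, so are their Taylor coefficients in $s$ up to order $d$. By Lemma~\ref{l:tail}, replacing each $\Gamma_Y$ by $G_Y$ changes those Taylor coefficients by at most $B\rho$. The resulting difference has total degree at most $d$, so all its coefficients are bounded in this way.
\end{proof}

\section{The universal factorization}

We now lift the polynomials $G_Y$ from a random plane to $\C^n$. Fix $\ba,\bv\in\C^n$ with $f(\bv)\ne0$ and put
\[
F(s,t;\by)=f(\ba+s\by+t\bv)/f(\bv),\qquad F_0(t)=F(0,t;\by).
\]
The monic polynomial $F_0$ does not depend on $\by$. Let $\beta$ be a nonempty set of distinct roots of $F_0$, of total multiplicity $m$. Let $z_\beta(s;\by)$ be the mean of the $m$ roots of $F(s,\cdot\,;\by)$ that tend to $\beta$ as $s\to0$. The argument principle and an integration by parts give, for small $s$,
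\begin{equation}\label{mean}
z_\beta(s;\by)=z_\beta(0)-\frac1{2\pi\sqrt{-1}\,m}\oint\log\frac{F(s,t;\by)}{F_0(t)}\,dt ,
\end{equation}
where the contour consists of small circles about the points of $\beta$. The coefficient of $s^i$ in $F$ is a form of degree $i$ in $\by$, so the same is true of $z_\beta$. For a collection $Y$ of $k$ disjoint sets $\beta$, we thus obtain a form of degree $k$,
\begin{equation}\label{gY}
g_Y(\by)=\text{the coefficient of $s^k$ in }\prod_{\beta\in Y}\bigl(-z_\beta(s;\by)\bigr).
\end{equation}

The algorithm has four steps.
\begin{enumerate}
\item Draw independent rounded Gaussian vectors $\ba,\bb,\bv\in\C^n$, and interpolate $F(s,t)=F(s,t;\bb)$.
\item Compute $R$, and find a pair $\tau,j$ satisfying (\ref{dom}).
\item Group the roots of $F_0$ into blocks, and the blocks into classes, by computing the connected components of $X\cap\{s=0\}$ and of $X$.
\item Return the factorization $\prod_Yg_Y^{m_Y}$, where $Y$ runs over the classes.
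\end{enumerate}
It reports failure if $f(\bv)=0$, or if two blocks of one class contain different numbers of roots.

\begin{lemma}\label{l:lift}
Fix a factorization $f^*=\alpha p_1^{e_1}\cdots p_k^{e_k}$. With probability at least $1-(d+1)^{-6d}$, the polynomial $F$ satisfies {\rm(\ref{hyp})}, and for every admissible $\delta$ with $\|f^*-f\|\le\delta^{14d^3}\|f\|$ the output $(\delta/4)$-refines this factorization. The same holds for unrounded Gaussian vectors.
\end{lemma}

\begin{proof}
We list the polynomials to which Lemma~\ref{l:typ} is applied. None of them depends on $\delta$.

First, we require $\bv$ to be typical for $f$ and for all $p_j$.

Second, for a form $p$ of degree $D\le d^2$, each coefficient of $p(\ba+s\bb+t\bv)$ is a polynomial in $(\ba,\bb,\bv)$ of norm at most $3^D\|p\|$. We require $(\ba,\bb,\bv)$ to be typical for these coefficients when $p=f$ and when $p=f^*-f$. Then $\|F\|\le B$, and $F^*=f^*(\ba+s\bb+t\bv)/f(\bv)$ satisfies
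\[
\|F^*-F\|\le B\|f^*-f\|/\|f\|\le B\rho^{7d^3}.
\]

Third, condition on $\bv$. The coefficients of the polynomial of critical values of $t\mapsto f(\bx+t\bv)/f(\bv)$ are forms $\widehat R_j(\bx)$ of degree less than $d^2$, and $R_j(s)=\widehat R_j(\ba+s\bb)$. We require $\ba$ to be typical for each $\widehat R_j$, and $(\ba,\bb)$ to be typical for each coefficient of $\widehat R_j(\ba+s\bb)$. This gives $\|R_j\|\le B\|\widehat R_j\|\le B|R_j(0)|$, so (\ref{hyp}) holds.

Fourth, condition on $\ba$ and $\bv$. Consider all ways to partition the distinct roots of $F_0$ into sets $\beta$, to partition these sets into collections $Y$, and to choose exponents $a_Y\in\{0,\dots,d\}$. There are at most $(d+1)^{3d}$ ways. For each $j$, and each choice with $\sum a_Y\deg g_Y=\deg p_j$, form
\[
E=\frac{p_j}{p_j(\bv)}-\prod_Yg_Y^{a_Y}.
\]
These forms do not depend on $\bb$, and we require $\bb$ to be typical for all of them.

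In total there are at most $(d+1)^{4d}$ requirements, so they all hold with the stated probability.

Apply Lemma~\ref{l:plane} with $P_j=p_j(\ba+s\bb+t\bv)/p_j(\bv)$ and $d_j=\deg p_j$. The coefficient of $s^{d_j}$ in $P_j$ is $p_j(\bb)/p_j(\bv)$. The coefficient of $s^{k_Y}$ in $G_Y$ is $g_Y(\bb)$, and $G_Y$ has total degree $k_Y$. Comparing the coefficients of $s^{d_j}$ in Lemma~\ref{l:plane} therefore gives $|E(\bb)|\le B\rho$ for the form $E$ defined by the actual blocks, classes and exponents $a_{jY}$. As $\bb$ is typical for this form, $\|E\|\le B\rho$. Finally $\|p_j/p_j(\bv)\|\ge1/B$, so
\[
\sin\Bigl(p_j,\prod_Yg_Y^{a_{jY}}\Bigr)\le B\rho\le\delta/4 .\qedhere
\]
\end{proof}

Lemma~\ref{l:lift} treats one nearby factorization at a time. A counting argument lets us treat all of them at once.

\begin{theorem}[Universal Factorization Theorem]\label{t:main}
There is a randomized algorithm that takes a black box for a nonzero form $f$ of degree $d$ in $n$ variables, together with an admissible $\delta$, and returns a factorization $g_1^{m_1}\cdots g_r^{m_r}$. With probability at least $9/10$, the following hold.
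\begin{itemize}
\item[\rm(i)] The backward error satisfies $\sin(f,g_1^{m_1}\cdots g_r^{m_r})\le\delta$.
\item[\rm(ii)] The output $\delta$-refines every factorization of every form $f^*$ with $\|f^*-f\|\le\delta^{14d^3}\|f\|$.
\end{itemize}
The algorithm makes $(d+1)^2$ calls to the black box and runs in time polynomial in $n$, $d$, $\log(1/\delta)$ and the bit length of the values returned. It outputs the degrees, the multiplicities, and a procedure that evaluates the $g_i$ at a given point to any number of bits, in polynomial time and with $(d+1)^2$ further calls. If $f$ has an arithmetic circuit of size $S$, then each $g_i$ has one of size $d^{O(1)}(S+n)$ over $\C$.
\end{theorem}

\begin{proof}
Part (i) is the case $f^*=f$, $k=1$, $e_1=1$ of part (ii).

For (ii), call the sequence $(\deg p_j,e_j)_{j\le k}$ the type of a factorization. There are at most $2^dd^d\le(d+1)^{2d}$ types. Fix a type, and measure the distance between two factorizations of that type by $\max_j\sin(p_j,p_j')$.

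Let $\mathcal N$ be a finite set of factorizations of this type, each within $\delta^{14d^3}\|f\|$ of $f$, with pairwise distances greater than $\delta/2$. For any one output there are at most $d^d$ matrices $(a_{ji})$ with $\sum_je_ja_{ji}=m_i$, because such a matrix distributes at most $d$ copies of factors among at most $d$ indices. By the triangle inequality, each matrix exhibits a $(\delta/4)$-refinement of at most one member of $\mathcal N$. On the other hand, Lemma~\ref{l:lift} shows that each member is $(\delta/4)$-refined with probability at least $1/2$. Taking expectations gives $|\mathcal N|\le2d^d$.

We can therefore choose a maximal such set for every type. These sets have at most $2(d+1)^{3d}$ members altogether. By Lemma~\ref{l:lift}, the output $(\delta/4)$-refines all of them with probability at least $1-2(d+1)^{-3d}>0.99$. By maximality, every factorization in (ii) is within $\delta/2$ of one of these members, and (ii) follows. Rounded Gaussian vectors can be sampled from fair coins in polynomial time with total variation error $0.01$.

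Steps 1 and 2 are exact computations with polynomials in at most three variables. The set $X\subset\mathbb{R}^4$ is defined by three inequalities of degree $O(d^2)$ and polynomial bit length, so Step 3 takes polynomial time.

To evaluate $g_Y$ at $\by$, interpolate $F(s,t;\by)$ and expand the logarithm in (\ref{mean}) to order $s^d$. The coefficient of $s^i$ has the form $N_i(t)/F_0(t)^i$ with a polynomial $N_i$, and its integral is a sum of residues at roots of $F_0$. Using the squarefree decomposition of $F_0$, each residue is expressed exactly as a rational function of the root, of polynomial size. The residues, and hence (\ref{gY}), can then be approximated to any number of bits in polynomial time. Each residue is also a fixed linear function of the coefficients of $N_i$. So the same computation is an arithmetic circuit with complex constants, consisting of $(d+1)^2$ evaluations of $f$ and $d^{O(1)}n$ further operations.
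\end{proof}

When $n$ is fixed, interpolation gives the coefficients of the $g_i$ to any accuracy in polynomial time.

\section{Recovery and the radius of irreducibility}

\begin{cor}\label{c:gap}
For admissible $\delta$, the cases $\rad(f)\le\delta^{14d^3}$ and $\rad(f)>\delta$ can be distinguished in randomized polynomial time. In the first case the algorithm finds a nontrivial factorization with backward error at most $\delta$.
\end{cor}

\begin{proof}
In the first case, Theorem~\ref{t:main}(ii) forces $\sum m_i\ge2$. In the second, Theorem~\ref{t:main}(i) forces $\sum m_i=1$.
\end{proof}

Following \cite{WZ}, a factorization manifold consists of the forms whose irreducible factors have prescribed degrees and multiplicities. The critical gap $\theta$ of a form $\tilde f$ is its distance to the union of those manifolds whose closures do not contain $\tilde f$.

\begin{cor}
Let $\tilde f=\alpha p_1^{e_1}\cdots p_k^{e_k}$, with the $p_j$ irreducible and pairwise nonproportional, have critical gap $\theta$. Suppose that $\|f\|=1$, that $\delta<\theta/2$ is admissible, and that $\|f-\tilde f\|\le\delta^{14d^3}$. Then with probability at least $9/10$, after reordering, the output is an irreducible factorization with $r=k$, $m_j=e_j$ and $\sin(p_j,g_j)\le\delta$.
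\end{cor}

\begin{proof}
By Theorem~\ref{t:main}, some multiple $\hat f$ of the output is within $2\delta<\theta$ of $\tilde f$. Moreover $\hat f$ is proportional to $\prod_jq_j^{e_j}$, where $q_j=\prod_ig_i^{a_{ji}}$ has the degree of $p_j$ and $\sin(p_j,q_j)\le\delta$. By the definition of $\theta$, the form $\tilde f$ is a limit of forms on the manifold of $\hat f$.

Normalize the factors along such a sequence and pass to a convergent subsequence. This shows that, in the limit, the number of irreducible factors counted with multiplicity cannot decrease, and the degree of the squarefree part cannot increase. The first fact makes every $q_j$ irreducible. The second makes the $q_j$ pairwise nonproportional. So the $q_j$ are exactly the $g_i$, and the multiplicities agree.
\end{proof}

The next statement says that restriction to a random plane preserves the distance to reducibility, up to bounds that involve only the degree.

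\begin{cor}[Numerical Bertini Theorem]
Let $f\ne0$ be a form of degree $d$ in any number of variables, and let $F=f(\ba+s\bb+t\bv)$ for independent standard complex Gaussian vectors $\ba,\bb,\bv$. With probability at least $9/10$,
\[
2^{-d^C}\rad(F)\;\le\;\rad(f)\;\le\;2^{d^C}\rad(F)^{1/(14d^3)} .
\]
\end{cor}

\begin{proof}
Let $gh$ be a nearest factorable form to $f$. As in the proof of Lemma~\ref{l:lift}, with probability at least $0.99$ the restriction of $f-gh$ has norm at most $B\|f-gh\|$, and $\|F\|\ge|f(\bv)|\ge\|f\|/B$. This gives the first inequality.

For the second, work on the event of Lemma~\ref{l:lift} for the trivial factorization $f^*=f$. Let $\delta$ be any admissible tolerance with $\delta^{14d^3}\ge\rad(F)$. Lemma~\ref{l:plane}, applied to $F/f(\bv)$ and a nearest factorable polynomial, shows that $\sum m_Y\ge2$. Lemma~\ref{l:lift} then gives $\rad(f)\le\delta$. The inequality follows by taking the infimum over such $\delta$. If there is no such $\delta$, it follows from $\rad(f)\le1$.
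\end{proof}

\section{Zero divisors on a chain of lines}

The lower bound rests on curves that are reducible to an extremely high accuracy in one sense, but only to a low accuracy in the usual sense. All lines below are taken from the family
\begin{equation}\label{fam}
t-2^is+4^i=0,\qquad i=1,2,\dots
\end{equation}
The lines with indices $i$ and $j$ meet at the abscissa $s=2^i+2^j$. Different pairs therefore meet at different positive abscissas, and no three lines are concurrent. We identify a line with its equation $t-\ell(s)$. In this section $q$ is an indeterminate, and a bar denotes reduction modulo $q$.

\begin{lemma}\label{l:chain}
Let $m\ge8$ be divisible by $4$, and put $K=m^3/16$ and $\A=\Q[q]/(q^K)$. Given distinct lines $L_1,\dots,L_m$ from {\rm(\ref{fam})}, one can compute in polynomial time polynomials $g,u,w,h\in\A[s,t]$, of total degrees at most $m,2m,2m,3m$ respectively, with the following properties.
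\begin{itemize}
\item[\rm(i)] The polynomial $g$ is monic in $t$ and $g=L_1\cdots L_m+qg_1+O(q^2)$, where $g_1\in\Q[s,t]$ is nonzero at each point $L_j\cap L_{j+1}$.
\item[\rm(ii)] Neither $\bar u$ nor $\bar w$ is divisible by $\bar g$.
\item[\rm(iii)] $uw=gh$ in $\A[s,t]$.
\end{itemize}
\end{lemma}

\begin{proof}
For $0<j<m$ let $P_j=L_j\cap L_{j+1}$. Let $P_0\in L_1$ and $P_m\in L_m$ be the points with $s=0$. We write points in homogeneous coordinates $(1,s,t)$, and we homogenize a polynomial to its stated degree before evaluating it. Consider the rational curve
\[
\gamma(x)=\sum_{i=0}^mq^{i(i-1)/2}x^iP_i
\]
and its reparametrizations, for $1\le j\le m$,
\[
\gamma_j(x)=q^{j(j-1)/2}\gamma(q^{1-j}x)=\sum_{i=0}^mq^{(i-j)(i-j+1)/2}x^iP_i .
\]
Modulo $q$ we have $\gamma_j\equiv x^{j-1}(P_{j-1}+xP_j)$, which parametrizes $L_j$.

The image of $\gamma$ lies on a curve of degree at most $m$. So there is a nonzero $g\in\Q[q][s,t]$ of degree at most $m$ with $g(\gamma)=0$, and we may assume $\bar g\neq0$. Then $\bar g$ vanishes on every $L_j$, so it is a constant multiple of $L_1\cdots L_m$. Divide $g$ by its coefficient of $t^m$, which is a unit of $\Q[[q]]$.

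For $0<j<m$, the polynomial $g$ vanishes at the point
\[
q^{j^2/2}\gamma(q^{1/2-j})=P_j+q^{1/2}(P_{j-1}+P_{j+1})+O(q^2).
\]
Taking the coefficient of $q$ gives
\[
g_1(P_j)=-L_j(P_{j+1})\,L_{j+1}(P_{j-1})\prod_{i\ne j,j+1}L_i(P_j)\ne0 .
\]
This proves (i).

The polynomials of total degree at most $2m$ and of degree less than $m$ in $t$ form a space of dimension $3m(m+1)/2$ over $\Q(q)$. For $p$ in this space, write $p(\gamma(x))=\sum_{k=0}^{2m^2}c_k(q)x^k$. Choose $u\ne0$ in the space with $c_k=0$ for $k<3m^2/2$, and $w\ne0$ with $c_k=0$ for $k>m^2/2$. Each choice imposes $3m^2/2$ linear conditions, so both are possible. Scale $u$ and $w$ to lie in $\Q[q][s,t]$ with nonzero reductions. These reductions have degree less than $m$ in $t$, which proves (ii).

For $p=u$ or $p=w$, let $o_j(p)\ge0$ be the order in $q$ of $p(\gamma_j)$. Then
\[
o_j(p)=mj(j-1)+\min_k\bigl(\ord_qc_k-(j-1)k\bigr).
\]
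The restrictions on $k$ give
\[
o_j(u)\ge o_{j+1}(u)+2m\bigl(\tfrac{3m}4-j\bigr),\qquad
o_{j+1}(w)\ge o_j(w)+2m\bigl(j-\tfrac m4\bigr).
\]
For $j\le m/2$, sum the first inequality over the indices from $j$ to $3m/4-1$. This gives
\[
o_j(u)\ge2m\bigl(1+2+\dots+\tfrac m4\bigr)\ge K .
\]
For $j>m/2$, summing the second over the indices from $m/4$ to $j-1$ gives $o_j(w)\ge K$ in the same way. Hence $(uw)(\gamma_j)\equiv0\pmod{q^K}$ for every $j$.

Divide in $\Q[[q]][s,t]$ to obtain $uw=gh+r$, where $\deg h\le3m$, $\deg r\le 4m$ and $\deg_tr<m$. Then $r(\gamma_j)\equiv0\pmod{q^K}$ for all $j$. If $r$ had order $e<K$ in $q$, the reduction of $r/q^e$ would be a nonzero polynomial of degree less than $m$ in $t$ that vanishes on all $m$ lines. This is impossible, which proves (iii).

The construction consists of solving linear systems of polynomial size over $\Q(q)$, and of division modulo $q^K$. It therefore takes polynomial time.
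\end{proof}

\section{The hardness of numerical factorization}

A {\bf balance system} has variables $\xi_1,\dots,\xi_N\in\{0,1\}$ and $J$ constraints of the form $\xi_i+\xi_j=\xi_k+\xi_l$, each with four distinct indices. We call $i,j$ the left indices of the constraint and $k,l$ the right indices. The two constant assignments are solutions. If $\xi$ is a solution, then so is its complement $1-\xi$.

\begin{lemma}\label{l:bal}
It is NP-hard to decide whether a balance system has a nonconstant solution.
\end{lemma}

\begin{proof}
It is NP-hard to decide whether given equations $x+y+z=1$, each in three distinct variables, have a solution in $\{0,1\}$ \cite{Schaefer}, \cite[LO4]{GJ}. Introduce two variables $o,e$. For each original variable $x$, introduce a variable $x'$ and the constraint $x+x'=o+e$. Replace each equation $x+y+z=1$ by $x+y=z'+o$.

If $o=e$, then all variables are equal. Otherwise we may complement the solution so that $o=0$ and $e=1$. The constraints then say that $x'=1-x$ and that the original equations hold.
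\end{proof}

Fix a balance system and an integer $m$ as in Lemma~\ref{l:chain}, and put $d=m(2J+N)$. For each constraint $c$, take a chain of $m$ unused lines and let $g_c,u_c,w_c,h_c$ be given by that lemma. Write $g_{c,1}$ for the coefficient of $q$ in $g_c$. On each line of the chain, at least one of $\bar u_c,\bar w_c$ vanishes identically, by (iii). By (ii) we can fix lines $L_c^u$ and $L_c^w$ of the chain on which $\bar u_c$ and $\bar w_c$, respectively, do not vanish identically.

For each variable $\nu$, take $m$ further unused lines and let $\Lambda_\nu$ be their product. We avoid the at most $4mJ$ lines that meet some $L^u_c$ at a zero of $\bar u_c$, or some $L_c^w$ at a zero of $\bar w_c$. All indices in (\ref{fam}) can then be taken to be at most $3d$. In the ring $\A[s,t][1/\prod_cg_c]$, define
\[
Q_\nu=\Lambda_\nu+qH_\nu,\qquad
H_\nu=1+\kappa\sum_{c:\ \nu\text{ left in }c}\frac{u_c}{g_c}+\kappa\sum_{c:\ \nu\text{ right in }c}\frac{w_c}{g_c}.
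\]
Here $\kappa>0$ is a rational number of polynomial bit length, small enough for two conditions to hold:
\begin{itemize}
\item[(a)] $\bar H_\nu\ne0$ at every point where two lines of $\Lambda_\nu$ meet;
\item[(b)] $|\kappa\bar u_c/\Lambda_\nu|$ and $|\kappa\bar w_c/\Lambda_\nu|$ are at most $|g_{c,1}|/5$, for all $\nu$, at every point where two consecutive lines of the chain $c$ meet.
\end{itemize}
For a solution $\xi$, let $n_c$ be the common value of the two sides of the constraint $c$, and put
\[
F_\xi=\prod_cg_c^{n_c}\prod_\nu Q_\nu^{\xi_\nu},\qquad
d_\xi=m\Bigl(\sum_cn_c+\sum_\nu\xi_\nu\Bigr),\qquad F=F_{(1,\dots,1)} .
\]

\begin{lemma}\label{l:yes}
Each $F_\xi$ is a polynomial in $\A[s,t]$ of total degree $d_\xi$, with coefficients of bit length $d^{O(1)}$, and $F=F_\xi F_{1-\xi}$. The polynomial $F$ has degree $d$ and can be computed in polynomial time.
\end{lemma}

\begin{proof}
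Expand the product. In each term, the contribution of the constraint $c$ is $g_c^{n_c}(u_c/g_c)^a(w_c/g_c)^b$ with $a,b\le n_c$. If $a\ge b$, this equals the polynomial $g_c^{n_c-a}u_c^{a-b}h_c^b$, by Lemma~\ref{l:chain}(iii). The case $a<b$ is symmetric. In both cases the degree is at most $m(n_c+a+b)$. This bounds the degree of $F_\xi$ by $d_\xi$, and the expansion also bounds the bit length. The degree is attained modulo $q$.

The identity $F=F_\xi F_{1-\xi}$ holds by definition in the localized ring. That ring contains $\A[s,t]$, because the $g_c$ are monic. Finally, $F$ is the exact quotient of the polynomial $\prod_\nu\bigl(Q_\nu\prod_{c\ni\nu}g_c\bigr)$ by the monic polynomial $\prod_cg_c^2$.
\end{proof}

Represent these polynomials with degree less than $K$ in $q$. We have $\bar F=\prod_c\bar g_c^{\,2}\prod_\nu\Lambda_\nu$, a product of $d$ lines in which the chain lines are doubled. To each line $L=t-\ell(s)$ of multiplicity $\mu$ we attach $\mu$ rational functions of $s$, called its {\bf sheets}. A line of $\Lambda_\nu$ has the single sheet
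\begin{equation}\label{sh1}
r=-\frac{\bar H_\nu}{\partial_t\Lambda_\nu}\bigg|_L .
\end{equation}
A line of the chain $c$ on which $\bar w_c$ vanishes identically has the two sheets
\begin{equation}\label{sh2}
r_\nu=-\frac{g_{c,1}+\kappa\bar u_c/\Lambda_\nu}{\partial_t\bar g_c}\bigg|_L,\qquad \nu\text{ left in }c .
\end{equation}
On every other line of that chain $\bar u_c$ vanishes identically, and we use (\ref{sh2}) with $\bar w_c$ and the right indices. The $d$ sheets are regarded as distinct objects even if two of them agree as functions. Each is $O(s)$ at infinity. Its poles are simple and lie at abscissas where its line meets another line.

The sheets describe the roots of $F$ to first order. For a new variable $T$,
\begin{equation}\label{first}
F\bigl(s,\ell(s)+qT\bigr)=q^\mu A_L(s)\prod_{r\text{ on }L}\bigl(T-r(s)\bigr)+O(q^{\mu+1}),
\qquad A_L=(\bar F/L^\mu)\big|_L .
\end{equation}
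To see this, expand in $\Q(s,T)[[q]]$. The formula defining $F$ holds modulo $q^K$ after multiplication by $\prod g_c^2$, and this product has order at most $2$ after the substitution. So we may use that formula with an error $O(q^{K-2})$.

On a line of $\Lambda_\nu$ we have $Q_\nu=q(T\partial_t\Lambda_\nu+\bar H_\nu)+O(q^2)$, and all other factors have order $0$. On a line of the chain $c$ where $\bar w_c=0$, each of the two left indices gives
\[
g_cQ_\nu=q\bigl(\Lambda_\nu(T\partial_t\bar g_c+g_{c,1})+\kappa\bar u_c\bigr)+O(q^2).
\]
Every other $Q_\nu$ equals $\Lambda_\nu+O(q)$ there, including those for the right indices, because $w_c=O(q)$. The remaining chain lines are symmetric. This proves (\ref{first}).

From now on we substitute a number $0<q\le2^{-d^C}$, so that $F$ is a polynomial in $s,t$ with $1/2\le\|F\|\le B$.

\begin{lemma}\label{l:no}
Suppose that $\|F-GH\|\le q^3\|F\|$, where $\deg G\le e$, $\deg H\le d-e$ and $0<e<d$. Then the balance system has a nonconstant solution $\xi$ with $d_\xi=e$.
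\end{lemma}

\begin{proof}
The coefficient of $t^d$ in $GH$ is nonzero. Hence $G$ has a nonzero constant coefficient at $t^e$, and the sum of the roots of $G(s,\cdot)$ is an affine function of $s$.

Let $s$ be one of the integers $-1,-2,\dots,-2^dd^2$. No two lines meet at this abscissa, and the numbers $\ell(s)$, $A_L(s)\neq0$ and $r(s)$ are rationals of bit length $d^{O(1)}$. By (\ref{first}), the polynomial $q^{-\mu}(GH)(s,\ell(s)+qT)$ differs from $A_L(s)\prod(T-r(s))$ by a polynomial in $T$ with coefficients at most $Bq$. Since $\mu\le2$, Rouch\'e's theorem gives $\mu$ roots that can be matched with the values $r(s)$ to within $B\sqrt q$. Doing this for every line, we match all $d$ roots of $(GH)(s,\cdot)$ with the $d$ sheets, so that each root has the form
\[
\ell(s)+q\,r(s)+O(Bq^{3/2}).
\]

The roots of $G(s,\cdot)$ thus select a set of $e$ sheets. Some set $S$ is selected at $d^2$ of our integers. At these integers, the function $r_S=\sum_{r\in S}r$ is within $B\sqrt q$ of one affine function. Its second divided differences at these points are therefore at most $B\sqrt q$ in modulus. They are rational numbers with denominators at most $B$, so they vanish. Hence $r_S$ agrees with an affine function at $d^2$ points. The difference of the two functions is $O(s)$ at infinity and has at most $\binom d2$ poles, all simple. It is therefore zero, and {\em $r_S$ has no poles}.

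At the abscissa where two lines $L=t-\ell$ and $L'=t-\ell'$ meet, only the sheets on $L$ and $L'$ can have poles. The polar parts involve the factor $1/(\ell-\ell')$ on $L$ and the factor $1/(\ell'-\ell)$ on $L'$. We examine three kinds of intersections.

{\em Two lines of $\Lambda_\nu$.} By (\ref{sh1}) and (a), their sheets have opposite nonzero residues. So $S$ contains both sheets or neither. Put $\xi_\nu=1$ if $S$ contains the sheets on the lines of $\Lambda_\nu$, and $\xi_\nu=0$ otherwise.

{\em The line $L=L_c^u$ and a line $L'$ of $\Lambda_\nu$, where $\nu$ is left in $c$.} The sheet $r_\nu$ on $L$ and the sheet on $L'$ have the same polar parts as
\[
-\frac{\kappa\bar u_c}{\Lambda_\nu\,\partial_t\bar g_c}\bigg|_L
\qquad\text{and}\qquad
-\frac{\kappa\bar u_c}{\bar g_c\,\partial_t\Lambda_\nu}\bigg|_{L'}
\]
respectively. The two residues are opposite, and they are nonzero by the choice of $L'$. The other sheet on $L$ is regular at this point. So $r_\nu\in S$ exactly when $\xi_\nu=1$. It follows that the number of sheets of $S$ on $L_c^u$ equals the left side of the constraint $c$. In the same way, the number on $L_c^w$ equals the right side.

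{\em Two consecutive lines $L,L'$ of the chain $c$.} By Lemma~\ref{l:chain}(i), the function $-g_{c,1}/\partial_t\bar g_c$ has a residue $\lambda\ne0$ on $L$ and the residue $-\lambda$ on $L'$. By (b), each sheet on $L$ has a residue within $|\lambda|/5$ of $\lambda$, and each sheet on $L'$ has a residue within $|\lambda|/5$ of $-\lambda$. At most four sheets are involved, so the numbers of sheets of $S$ on $L$ and on $L'$ differ by at most $4/5$. They are therefore equal.

Consequently $S$ has the same number of sheets on all lines of a chain, and that number equals both sides of the constraint. Thus $\xi$ is a solution and $d_\xi=|S|=e$. Since $0<e<d$, this solution is not constant.
\end{proof}

\begin{theorem}[Factorization Hardness Theorem]\label{t:hard}
Let $\eta>0$, and let $C$ be any sufficiently large integer. Given the dense coefficient list of a polynomial $F\in\Q[s,t]$ of total degree $d$, and with $\delta=2^{-3d^C}$, it is NP-hard to distinguish
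\[
\rad(F)\le\delta^{d^{3-\eta}}\qquad\text{from}\qquad\rad(F)>\delta .
\]
\end{theorem}

\begin{proof}
Given a balance system, let $m\ge8$ be the least multiple of $4$ with $m^\eta\ge50(2J+N)^3$. Construct $F$ with $q=2^{-d^C}$, so that $\delta=q^3$. For fixed $\eta$ and $C$ this takes polynomial time.

If the system has no nonconstant solution, then $\rad(F)>\delta$ by Lemma~\ref{l:no}. If $\xi$ is a nonconstant solution, then $0<d_\xi<d$, and Lemma~\ref{l:yes} gives
\begin{equation}\label{close}
\|F-F_\xi F_{1-\xi}\|/\|F\|\le Bq^K\le q^{K-1}\le\delta^{m^3/50}.
\end{equation}
By the choice of $m$ we have $m^3/50\ge d^{3-\eta}$. The theorem now follows from Lemma~\ref{l:bal}.
\end{proof}

The gap in this theorem absorbs any change of norm by a factor $2^{d^{O(1)}}$. In particular, Kaltofen's decision problem is NP-hard in every $\ell^p$ coefficient norm and in the Bombieri norm.

The same construction shows that the exponent in Theorem~\ref{t:main} has the right order, even if running time is ignored.

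\begin{cor}
Let $d\ge48$ be divisible by $24$, and let $\delta=2^{-3d^C}$. There is a bivariate polynomial $F$ of degree $d$ such that no single factorization $\delta$-refines all factorizations within $\delta^{d^3/10800}\|F\|$ of $F$.
\end{cor}

\begin{proof}
Use the single constraint $\xi_1+\xi_2=\xi_3+\xi_4$, with $m=d/6$ and $q^3=\delta$. By (\ref{close}), the factorizations $F$, $F_{1010}F_{0101}$ and $F_{1001}F_{0110}$ all lie within the stated distance. Suppose that one factorization $\delta$-refines all three.

Its product has backward error at most $\delta$, and every nonconstant solution has $d_\xi=d/2$. By Lemma~\ref{l:no}, each of its factors has degree $d/2$, so there are exactly two of them, counted with multiplicity. One of the two is within $\delta$ of $F_{1010}$, in the metric $\sin$, and also within $\delta$ of $F_{1001}$ or of $F_{0110}$. But these three polynomials are within $Bq$ of different monic products of lines with integer coefficients. Their mutual distances therefore exceed $1/B>2\delta$, a contradiction.
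\end{proof}

\section{Conclusions}

Numerical factorization is tractable for every input, in any number of variables, once the data carry $14d^3$ times as many digits as are asked of the answer. At that accuracy, all nearby factorizations are regroupings of a single one, and this one can be computed from $(d+1)^2$ values of the polynomial. A factor of order $d^3$ is necessary for such a common refinement to exist. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no factor $d^{3-\eta}$ suffices even for detecting in polynomial time that a nearby factorization exists.

These are worst-case statements about multiprecision computation. The requirement $\delta\le2^{-d^C}$ adds a polynomial number of bits that we have not tried to minimize, and the algorithm has not been designed or tested for practical speed.

\begin{thebibliography}{99}
\small

\bibitem{BCGW} C. Bajaj, J. Canny, T. Garrity and J. Warren, Factoring rational polynomials over the complex numbers, {\em SIAM J. Comput.} 22 (1993), 318--331.

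\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy, {\em Algorithms in Real Algebraic Geometry}, 2nd ed., Springer, 2006.

\bibitem{BDS} C. S. Bhargav, P. Dwivedi and N. Saxena, A primer on the closure of algebraic complexity classes under factoring, arXiv:2506.19604.

\bibitem{CGHN} Y. Cao, X.-S. Gao, Q.-L. Huang and J. Nie, Irreducibility testing of sparse polynomials over integers is NP-hard and probabilistic polynomial time, arXiv:2610.37179.

\bibitem{CW} A. Carbery and J. Wright, Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb{R}^n$, {\em Math. Res. Lett.} 8 (2001), 233--248.

\bibitem{GH} A. Galligo and M. van Hoeij, Approximate bivariate factorization: a geometric viewpoint, {\em Proc. SNC 2007}.

\bibitem{GKMYZ} S. Gao, E. Kaltofen, J. May, Z. Yang and L. Zhi, Approximate factorization of multivariate polynomials via differential equations, {\em Proc. ISSAC 2004}.

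\bibitem{GSZ} L. D. Garc\'{\i}a-Puente, F. Sottile and C. Zhu, Toric degenerations of B\'ezier patches, {\em ACM Trans. Graph.} 30 (2011).

\bibitem{GJ} M. R. Garey and D. S. Johnson, {\em Computers and Intractability}, Freeman, 1979.

\bibitem{HKL} M. A. Hitz, E. Kaltofen and Y. N. Lakshman, Efficient algorithms for computing the nearest polynomial with a real root and related problems, {\em Proc. ISSAC 1999}.

\bibitem{Kal89} E. Kaltofen, Factorization of polynomials given by straight-line programs, in {\em Randomness and Computation}, JAI Press, 1989, 375--412.

\bibitem{Kal95} E. Kaltofen, Effective Noether irreducibility forms and applications, {\em J. Comput. System Sci.} 50 (1995), 274--295.

\bibitem{Kal00} E. Kaltofen, Challenges of symbolic computation: my favorite open problems, {\em J. Symbolic Comput.} 29 (2000), 891--919.

\bibitem{KM} E. Kaltofen and J. May, On approximate irreducibility of polynomials in several variables, {\em Proc. ISSAC 2003}.

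\bibitem{KMYZ} E. Kaltofen, J. May, Z. Yang and L. Zhi, Approximate factorization of multivariate polynomials using singular value decomposition, {\em J. Symbolic Comput.} 43 (2008), 359--376.

\bibitem{KT} E. Kaltofen and B. M. Trager, Computing with polynomials given by black boxes for their evaluations, {\em J. Symbolic Comput.} 9 (1990), 301--320.

\bibitem{Rup} W. M. Ruppert, Reducibility of polynomials $f(x,y)$ modulo $p$, {\em J. Number Theory} 77 (1999), 62--70.

\bibitem{SSKS} T. Sasaki, M. Suzuki, M. Kol\'a\v{r} and M. Sasaki, Approximate factorization of multivariate polynomials and absolute irreducibility testing, {\em Japan J. Indust. Appl. Math.} 8 (1991), 357--375.

\bibitem{Schaefer} T. J. Schaefer, The complexity of satisfiability problems, {\em Proc. STOC 1978}, 216--226.

\bibitem{Sch} A. Sch\"onhage, {\em The fundamental theorem of algebra in terms of computational complexity}, technical report, Universit\"at T\"ubingen, 1982.

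\bibitem{SS} J. T. Schwartz and M. Sharir, On the ``piano movers'' problem II, {\em Adv. in Appl. Math.} 4 (1983), 298--351.

\bibitem{SVW} A. J. Sommese, J. Verschelde and C. W. Wampler, Numerical factorization of multivariate complex polynomials, {\em Theoret. Comput. Sci.} 315 (2004), 651--669.

\bibitem{WZ} W. Wu and Z. Zeng, The numerical factorization of polynomials, {\em Found. Comput. Math.} 17 (2017), 259--286; arXiv:2103.04888.

\end{thebibliography}

\end{document}
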